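\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand\les{\lesssim}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\renewcommand\S{\mathbb{S}}
\renewcommand\H{\mathbb{H}}
\newcommand\calA{\mathcal{A}}
\newcommand\calU{\mathcal{U}}
\newcommand\calV{\mathcal{V}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Cubic NLS and Schr\"odinger maps with bounded data in one spatial dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cubic Schr\"odinger equation on the line, focusing or
defocusing, has a unique global solution whenever the datum and its first four
derivatives are bounded. In the focusing case the amplitude grows at most
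linearly in time, and this rate is attained.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the cubic Schr\"odinger equation in $\R^{1+1}$,
\begin{equation}\label{NLS}
 iq_t+q_{xx}+2\kappa|q|^2q=0,\qquad q(0)=q_0,\qquad \kappa=\pm1,
\end{equation}
for data which are bounded, but which need not decay, be periodic or have
limits at infinity. The equation is focusing for $\kappa=1$ and defocusing for
$\kappa=-1$. It is the Coulomb gauge form of the Schr\"odinger map equation
with target $\S^2$, respectively $\H^2$, see \cite{Ha}, \cite{CSU}. Among its
symmetries are the Galilean boosts
\[
 q(t,x)\to e^{i(cx-c^2t)}q(t,x-2ct),\qquad c\in\R .
\]

Local solutions for bounded data with two bounded derivatives are provided by
the theory in modulation spaces, see \cite{BO}. The difficulty is to continue
them. All the usual conserved quantities are infinite, and waves travel at
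arbitrarily high speed. If a conservation law is localized, then its flux has
one more derivative than its density, so the estimates do not close.

Global solutions are known when the behavior at infinity is prescribed. This
covers decaying data \cite{Ts}, \cite{HKV}, periodic data \cite{B93}, and, in
the defocusing case, data whose modulus tends to a constant \cite{Zh} and sums
of a periodic and a decaying function \cite{KK}. It also covers slowly decaying
data in spaces based on $L^p$ with $p<\infty$, see \cite{DSS2}, \cite{Kl}. For
almost periodic data there is a local theory \cite{Oh1}, and there are global
results for special classes in the defocusing case \cite{BE}, \cite{Oh2}.
Bourgain \cite{B00} treated the random data of the defocusing Gibbs measure.

The problem for general bounded data was studied by Dodson, Soffer and Spencer
\cite{DSS1}. They proved polynomial bounds on the lattice. On the line they
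obtained local solutions for analytic data, and global solutions when the
nonlinearity is regularized. To our knowledge, global existence for \eqref{NLS}
with arbitrary smooth bounded data has remained open for both signs. Our main
result settles this question.

\begin{theo}\label{MT}
Let $\kappa=\pm1$ and $q_0\in C^4_b$.

i) The problem \eqref{NLS} has a unique global solution $q\in C(\R;C^2_b)$. If
$q_0\in C_b^\infty$, then $q$ is smooth and all its derivatives are bounded on
bounded time intervals. If $q_0$ is almost periodic, then so is $q(t)$, with
frequencies in the group generated by those of $q_0$.

ii) If $\kappa=1$, then
\begin{equation}\label{foc}
 \|q(t)\|_{L^\infty}\le C(\|q_0\|_{C^4_b})\,(1+|t|).
\end{equation}

iii) If $\kappa=-1$ and $q_0\in C^k_b$ for an integer $k\ge4$, then
\begin{equation}\label{defoc}
 \|q(t)\|_{L^\infty}\le C(k,\|q_0\|_{C^k_b})\,(1+|t|)^{\frac1{k-1}}.
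\end{equation}
\end{theo}

For instance, every trigonometric polynomial, such as
$a\cos x+b\cos\sqrt2x$, generates a global solution. There is no restriction on
the amplitudes, on the frequencies or on the spectrum of the Lax operator. For
smooth defocusing data the growth is slower than any power of $t$. The focusing
case is different, since there the bound \eqref{foc} is optimal.

\begin{theo}\label{sharp}
Let $\kappa=1$. There is $q_0\in C_b^\infty$ whose solution satisfies
$\|q(N)\|_{L^\infty}\ge N$ for every positive integer $N$.
\end{theo}

In geometric terms these results describe Schr\"odinger maps of infinite energy.

\begin{theo}\label{maps}
Let $u_0:\R\to\S^2$ satisfy $\partial_xu_0\in C_b^\infty$. Then the problem
\begin{equation}\label{SM}
 u_t=u\times u_{xx},\qquad u(0)=u_0
\end{equation}
has a unique global smooth solution all of whose derivatives are bounded on
bounded time intervals. It satisfies $\|u_x(t)\|_{L^\infty}\le C(u_0)(1+|t|)$,
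and this rate is attained.
\end{theo}

Our argument has a parallel in the work of Bejenaru, Ionescu, Kenig and
Tataru \cite{BIKT} on equivariant Schr\"odinger maps in the plane. Their gauge
field solves a cubic system with no useful conserved quantity above $L^2$, and
they find the missing control at the level of the map. The map is rebuilt from
the field by solving an ODE from spatial infinity. The local conservation law
for its third component then has a flux which contains no derivative of the
field.

We carry out a similar reconstruction for all Galilean boosts of $q$ at once, and we
let the boost become complex. The resulting ODE is the system of Zakharov and
Shabat \cite{ZS}, and its solutions from infinity are the Weyl solutions. For
each value of the spectral parameter, the conservation law of the map becomes a
transport identity along one family of straight lines, see Lemma
\ref{transport}. This takes the place of finite speed of propagation. The
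estimates for different values of the parameter are combined by the maximum
principle when $\kappa=1$, and by Cauchy's theorem when $\kappa=-1$.

Weyl functions were used by Kotani \cite{Ko} to construct KdV flows for
non-decaying data. In the defocusing case we measure a hyperbolic distance
between the two Weyl functions, which is an idea from the theory of
reflectionless operators, see Remling \cite{Re}.

Some smoothness of the data is natural, because the linear flow is unbounded on
$L^\infty$. We do not claim that four derivatives, or the exponent in
\eqref{defoc}, are optimal. The argument uses the Lax pair and does not apply
to other power nonlinearities.

\subsection{Definitions and notations.}
We denote by $C^k_b$ the space of functions on $\R$ with $k$ bounded continuous
derivatives, and $C_b^\infty=\bigcap_k C^k_b$. A solution is called
\emph{regular} if it is smooth and all its derivatives are bounded on compact
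time intervals. The spectral parameter is always written as
$\lambda=\xi+i\eta$, and $f^\sharp(\lambda)=\overline{f(\bar\lambda)}$. For
matrices $\|\cdot\|$ is the operator norm, and $\sigma_3=\mathrm{diag}(1,-1)$.

We use three facts from potential theory, see \cite{Ra}.
\begin{itemize}
\item If $Y$ is a holomorphic matrix function, then $\log\|Y\|$ is subharmonic.
\item (Phragm\'en--Lindel\"of) Let $w$ be subharmonic and bounded above on an
open subset of the upper half plane, and continuous on its closure. Then $w$ is
bounded above by its supremum over the boundary.
\item In the upper half disc of radius $\rho$ centered at $\xi\in\R$, the
harmonic measure of the arc at the point $\xi+i\eta$ is
$\frac4\pi\arctan\frac\eta\rho\le\frac{2\eta}\rho$.
\end{itemize}

\section{The Coulomb frame and its complex boosts}\label{frame}

\subsection{The Coulomb gauge}\label{CG}
We recall the relation between \eqref{SM} and \eqref{NLS}. Let $u$ be a smooth
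map into $\S^2$, let $v$ be a unit tangent field along $u$, and let
$w=u\times v$. With $\partial_0=\partial_t$ and $\partial_1=\partial_x$, set
$\psi_j=\partial_ju\cdot(v+iw)$ and $A_j=\partial_jv\cdot w$. Then
\begin{equation}\label{return}
 \partial_ju=\Re\psi_j\,v+\Im\psi_j\,w,\quad
 \partial_jv=-\Re\psi_j\,u+A_jw,\quad
 \partial_jw=-\Im\psi_j\,u-A_jv .
\end{equation}
The compatibility conditions of this linear system are
\begin{equation}\label{compat}
 (\partial_0+iA_0)\psi_1=(\partial_1+iA_1)\psi_0,\qquad
 \partial_1A_0-\partial_0A_1=\Im(\psi_1\bar\psi_0).
\end{equation}
We choose $v$ so that $A_1=0$ everywhere and $A_0=-\frac12|\psi_1|^2$ at $x=0$.
Then \eqref{SM} reads $\psi_0=i\partial_x\psi_1$. By \eqref{compat} we have
$A_0=-\frac12|\psi_1|^2$ everywhere, and $q=\frac12\psi_1$ solves \eqref{NLS}
with $\kappa=1$.

Conversely, let $q$ be such a solution. Then $\psi_1=2q$, $\psi_0=2iq_x$,
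$A_1=0$, $A_0=-2|q|^2$ satisfy \eqref{compat}. Hence \eqref{return} has a
unique solution with a given frame at one point, and its component $u$ solves
\eqref{SM}.

\subsection{The boosted frames}
Let $q$ be a regular solution of \eqref{NLS}, with either sign. For
$\lambda\in\C$ we consider the system
\begin{equation}\label{lax}
 \phi_x=\calU\phi,\qquad \phi_t=\calV\phi,\qquad \phi=(\phi_1,\phi_2)^T,
\end{equation}
where
\[
 \calU=\begin{pmatrix}-i\lambda&q\\-\kappa\bar q&i\lambda\end{pmatrix},\qquad
 \calV=2\lambda\,\calU+
 \begin{pmatrix}i\kappa|q|^2&iq_x\\ i\kappa\bar q_x&-i\kappa|q|^2\end{pmatrix}.
\]
The compatibility condition $\calU_t-\calV_x+[\calU,\calV]=0$ is \eqref{NLS}.
Thus a solution of \eqref{lax} is determined by its value at one point, and the
transition matrix between any two points is entire in $\lambda$. Both matrices
are traceless, so the Wronskian of two solutions is constant in $(t,x)$.

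For $\kappa=1$ and $\lambda=0$ this is the spinor form of \eqref{return}.
Indeed, $A=|\phi_1|^2-|\phi_2|^2$ and $Z=-2i\phi_1\bar\phi_2$ satisfy
\[
 \partial_xA=\Im(\psi_1\bar Z),\qquad \partial_xZ=iA\psi_1,\qquad \psi_1=2q .
\]
This is the system which recovers $u_3$ and $w_3-iv_3$ in \cite{BIKT}. Other
real values of $\lambda$ give the frames of the Galilean boosts of $q$.

\begin{lema}\label{transport}
If $\phi$ solves \eqref{lax}, then $h=|\phi_1|^2+\kappa|\phi_2|^2$ satisfies
\begin{equation}\label{hid}
 \partial_xh=2\eta\,(|\phi_1|^2-\kappa|\phi_2|^2),\qquad
 (\partial_t-4\xi\partial_x)h=-8\eta\,\Im(q\bar\phi_1\phi_2).
\end{equation}
\end{lema}

\begin{proof}
A matrix with imaginary diagonal whose off-diagonal entries are $a$ and
$-\kappa\bar a$ does not contribute to the derivative of $h$. In $\calU$ this
leaves $\eta\sigma_3$, which gives the first identity. In $\calV$ the diagonal
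term $-2i\lambda^2\sigma_3$ contributes
$8\xi\eta(|\phi_1|^2-\kappa|\phi_2|^2)=4\xi\partial_xh$. The off-diagonal part
of $2\lambda\calU$ contributes
$4\Re\big(\lambda(q\bar\phi_1\phi_2-\bar q\phi_1\bar\phi_2)\big)
=-8\eta\Im(q\bar\phi_1\phi_2)$.
\end{proof}

For real $\lambda$ the lemma says that $h$ is constant, which expresses the
orthonormality of the frame. If we differentiate the second identity in $x$,
divide by $2\eta$ and let $\lambda\to0$, we obtain the local conservation law
for $A$.

\subsection{Recovering the frame from infinity.}
We now work at a fixed time. For $R\ge1$ let
\[
 \Omega_k(R)=\{\lambda:\ |\lambda|\ge R,\ \eta\ge R|\lambda|^{-k}\}.
\]

\begin{prop}\label{weyl}
Let $k\ge4$ and $\|q\|_{C^k_b}\le M$. There is $R=R(k,M)\ge1$ with the
following properties for $\lambda\in\Omega_k(R)$.

i) The equation $\phi_x=\calU\phi$ has nonzero solutions $\phi^\pm$ which decay
exponentially as $x\to\pm\infty$. They are unique up to constant factors.

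ii) We have $\phi^+=\phi^+_2\,(m_+,1)^T$ and $\phi^-=\phi^-_1\,(1,m_-)^T$,
where $|m_\pm|\le\frac12$ and $m_\pm(x,\cdot)$ are holomorphic near
$\Omega_k(R)$.

iii) Uniformly in $x$, with constants depending only on $k$ and $M$,
\begin{align}
 \Big|m_+-\frac{q}{2i\lambda}\Big|+\Big|m_--\frac{\kappa\bar q}{2i\lambda}\Big|
 &\les\frac1{|\lambda|^2}+\frac1{\eta|\lambda|^k},\label{masym}\\
 |m_++\kappa\overline{m_-}|&\les\frac\eta{|\lambda|^2}+\frac1{\eta|\lambda|^k}.
 \label{defect}
\end{align}
\end{prop}

\begin{proof}
We first diagonalize the system up to a small error. Let
\[
 g=\sum_{j=1}^k\frac{c_j(x)}{(2i\lambda)^j},\qquad c_1=q,\qquad
 c_{j+1}=-\partial_xc_j+\kappa\bar q\sum_{a+b=j}c_ac_b .
\]
The coefficient $c_j$ involves $j-1$ derivatives of $q$. By construction
\[
 r:=-2i\lambda g+q+\kappa\bar qg^2-\partial_xg=O(|\lambda|^{-k}),
 \qquad|\lambda|\ge1 .
\]
For large $|\lambda|$ define
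\[
 G=(1+\kappa gg^\sharp)^{-\frac12}
 \begin{pmatrix}1&g\\-\kappa g^\sharp&1\end{pmatrix}.
\]
Then $\det G=1$, and $G$ preserves the form $h$ when $\lambda$ is real. The
substitution $\phi=Gp$ gives
\[
 p_x=\begin{pmatrix}d&e\\-\kappa e^\sharp&-d\end{pmatrix}p,\qquad d^\sharp=-d .
\]
The stated symmetries hold for real $\lambda$ because $h$ is preserved, and
then for all large $\lambda$ by analytic continuation. From
\[
 (\calU-\partial_x)\binom g1=(i\lambda-\kappa\bar qg)\binom g1+\binom r0
\]
we read $e=r/(1+\kappa gg^\sharp)=O(|\lambda|^{-k})$.

Since $G=I+O(1/\lambda)$, the function $d+i\lambda$ is a bounded holomorphic
function of $1/\lambda$ near $0$, uniformly in $x$. It is therefore Lipschitz
in $1/\lambda$ on a smaller disc, and so is $g$. Using $d^\sharp=-d$ and
$|1/\lambda-1/\bar\lambda|=2\eta|\lambda|^{-2}$, we obtain
\begin{equation}\label{lip}
 |\Re d-\eta|+|g(\lambda)-g(\bar\lambda)|\les\eta|\lambda|^{-2}.
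\end{equation}
In particular $\Re d\ge\eta/2$ if $R$ is large.

The ratio $n=p_1/p_2$ must solve $n_x=2dn+e+\kappa e^\sharp n^2$. We solve this
equation from $+\infty$:
\[
 n(x)=-\int_x^\infty\exp\Big(-2\int_x^yd\Big)(e+\kappa e^\sharp n^2)(y)\,dy .
\]
The kernel is bounded by $e^{-\eta(y-x)}$, and
$\eta^{-1}|\lambda|^{-k}\le R^{-1}$. For large $R$ the right-hand side is thus a
contraction on the unit ball of $L^\infty$, for $\lambda\in\Omega_k(R/2)$. The
fixed point is holomorphic in $\lambda$ and satisfies
$|n|\les\eta^{-1}|\lambda|^{-k}$. Finally
$\partial_xp_2=-(d+\kappa e^\sharp n)p_2$, where
$\Re(d+\kappa e^\sharp n)\ge\eta/4$. Hence $p$ decays exponentially at
$+\infty$, and
\[
 m_+=\frac{g+n}{1-\kappa g^\sharp n}=g+O(\eta^{-1}|\lambda|^{-k}).
\]
Solving for $p_2/p_1$ from $-\infty$ gives in the same way
$m_-=-\kappa g^\sharp+O(\eta^{-1}|\lambda|^{-k})$. These two formulas imply ii)
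and \eqref{masym}, and together with \eqref{lip} they imply \eqref{defect}. Two
solutions which decay at the same end have zero Wronskian, which gives the
uniqueness in i).
\end{proof}

\section{The Cauchy problem}

The goal of this section is to show that the $L^\infty$ norm controls the
solution. A wave of frequency $N$ travels a distance of order $N$ in unit time,
so we measure it by averages over intervals of that length. Let $P_N$,
$N=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections, and set
\[
 \|f\|_{[N]}=\sup_{a\in\R}N^{-\frac12}\|f\|_{L^2(a,a+N)},\qquad
 \|f\|_{X^s}=\sum_NN^s\|P_Nf\|_{[N]} .
\]

\begin{lema}\label{spaces}
Let $s\ge1$.

i) $W^{k,\infty}\subset X^s$ for integers $k>s$, and $X^{j+1}\subset C^j_b$ for
integers $j\ge0$.

ii) $e^{it\partial_x^2}$ is a strongly continuous group on $X^s$.

iii) $\|fg\|_{X^s}\les\|f\|_{X^s}\|g\|_{L^\infty}+\|f\|_{L^\infty}\|g\|_{X^s}$.
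\end{lema}

The proof is given in the Appendix. The local theory follows from it.

\begin{theo}\label{CT}
Let $s\ge1$ and $q_0\in X^s$. Then \eqref{NLS} has a unique maximal solution
$q\in C(I;X^s)$, with the following properties.

i) (Continuation) If $J\subset I$ is a bounded interval containing $0$ and
$|q|\le\calA$ on $J\times\R$, then
$\|q\|_{L^\infty(J;X^s)}\le C(s,|J|,\calA)\|q_0\|_{X^s}$. In particular $q$ is
unbounded near any finite endpoint of $I$.

ii) (Lipschitz dependence) Two solutions bounded by $K$ in $L^\infty(J;X^s)$
satisfy
$\|q-\tilde q\|_{L^\infty(J;X^s)}\le C(s,|J|,K)\|q_0-\tilde q_0\|_{X^s}$.

iii) (Regularity) If $q_0\in C^\infty_b$, then $I$ does not depend on $s$ and
$q$ is regular.

iv) (Uniqueness) There is at most one distributional solution in
$L^\infty(J;W^{2,\infty})$ with a given datum.
\end{theo}

\begin{proof}
By Lemma \ref{spaces}, $X^s$ is an algebra and
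$\||q|^2q\|_{X^s}\les\|q\|_{L^\infty}^2\|q\|_{X^s}$. The contraction principle
and Gronwall's inequality, applied to the Duhamel formula, give the solution
and parts i) and ii). Part iii) follows from i), the embeddings and the
equation.

A solution as in iv) is Lipschitz in time with values in $L^\infty$. It belongs
to $C(J;X^1)$, because
\begin{equation}\label{interp}
 \|f\|_{X^1}\les\sum_NN\min\big(\|f\|_{L^\infty},N^{-2}\|f\|_{W^{2,\infty}}\big)
 \les\|f\|_{L^\infty}^{\frac12}\|f\|_{W^{2,\infty}}^{\frac12}.
\end{equation}
It satisfies the Duhamel formula, by uniqueness for the linear equation in
tempered distributions. Hence ii) applies with $s=1$.
\end{proof}

\section{A priori bounds}\label{apriori}

This section contains the main estimate.

\begin{theo}\label{bound}
Let $q$ be a regular solution of \eqref{NLS} on $[0,t]\times\R$. Then
\eqref{foc} holds if $\kappa=1$, and \eqref{defoc} holds if $\kappa=-1$.
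\end{theo}

By translation invariance it is enough to estimate $q(t,0)$. We take $k=4$ in
the focusing case, and we set
\[
 M=\|q_0\|_{C^k_b},\qquad R=R(k,M),\qquad \calA=\sup_{[0,t]\times\R}|q| .
\]
The constants $C$ and the implicit constants depend only on $k$ and $M$, unless
we say that they depend on the solution.

For $\lambda\in\Omega_k(R)$ let $\phi^\pm$ be the solutions given by Proposition
\ref{weyl} at time $0$, normalized by $\phi^+_2=\phi^-_1=1$ at $x=0$. We extend
them to $[0,t]\times\R$ by \eqref{lax}. They are holomorphic in $\lambda$.

For fixed $\lambda$ the matrix $\calV$ is bounded, so $\phi^\pm(s,\cdot)$ still
decay exponentially at $\pm\infty$. By the uniqueness in Proposition
\ref{weyl}, there is $R_1\ge R$ such that for $\lambda\in\Omega_k(R_1)$ the
ratios
\[
 m_+=\phi_1^+/\phi_2^+,\qquad m_-=\phi^-_2/\phi_1^-
\]
satisfy \eqref{masym} at all times $s\in[0,t]$. Here $R_1$ and the implicit
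constant depend on the solution. We use this information only in the limit
$\lambda\to\infty$.

\subsection{The focusing case.}
Let $\Phi(y,\lambda)$ be the transition matrix of \eqref{lax} from $(0,y)$ to
$(t,0)$. It is entire in $\lambda$ and has determinant one. Since now
$h=|\phi|^2$, Lemma \ref{transport} gives for $\eta\ge0$
\begin{equation}\label{logid}
 \big|\partial_x\log|\phi|\big|\le\eta,\qquad
 \big|(\partial_t-4\xi\partial_x)\log|\phi|\big|\le2\eta|q| .
\end{equation}
The second inequality singles out the line from $(0,4\xi t)$ to $(t,0)$.
Accordingly we define, in the closed upper half plane,
\[
 F(\lambda)=\log\|\Phi(4\xi t,\lambda)\| .
\]
By \eqref{logid}, $\Phi$ is unitary for real $\lambda$, and
\begin{equation}\label{crude}
 0\le F(\lambda)\le2\eta\calA t,\qquad
 \big|\log\|\Phi(y,\lambda)\|-\log\|\Phi(y',\lambda)\|\big|\le\eta|y-y'| .
\end{equation}
The function $F$ need not be subharmonic. We compare it with two subharmonic
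functions, one away from the real axis and one close to it.

\medskip
\emph{Step 1. Comparison away from the real axis.} Let
$\Omega=\Omega_2(R)\subset\Omega_4(R)$. By \eqref{masym} and \eqref{defect}, at
time $0$ we have on $\Omega$
\begin{equation}\label{m0}
 |m_\pm|\les|\lambda|^{-1},\qquad
 |m_++\overline{m_-}|\les|\lambda|^{-2}+\eta|\lambda|^{-2}.
\end{equation}
Consider the matrices, written by columns,
\[
 Y(\lambda)=\big(e^{2i\lambda^2t}\phi^-,\ e^{-2i\lambda^2t}\phi^+\big)(t,0),
 \qquad
 B(\lambda)=\big(e^{2i\lambda^2t}\phi^-,\ e^{-2i\lambda^2t}\phi^+\big)(0,4\xi t).
\]
Then $Y$ is holomorphic on $\Omega$ and $Y=\Phi(4\xi t,\lambda)B$. Moreover
\begin{equation}\label{det}
 \det Y=\det B=1-(m_+m_-)(0,0)=1+O(|\lambda|^{-2}),\qquad|\det B|\ge\tfrac34 .
\end{equation}
By \eqref{hid} and \eqref{m0}, at time $0$ we have
\[
 \partial_x\log|\phi^\pm|=\mp\eta\,\frac{1-|m_\pm|^2}{1+|m_\pm|^2}
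 =\mp\eta+O(\eta|\lambda|^{-2}).
\]
We integrate from $0$ to $4\xi t$. The main term cancels against
$|e^{\mp2i\lambda^2t}|=e^{\pm4\xi\eta t}$. Hence both columns of $B$ have length
$\exp O(|\lambda|^{-2}+t\eta|\lambda|^{-1})$. After normalization, their inner
product has modulus at most $|m_++\overline{m_-}|$. It follows that
\[
 \log\|B\|\le C\big(|\lambda|^{-2}+(1+t)\eta|\lambda|^{-1}\big).
\]
Since $\|B^{-1}\|=\|B\|/|\det B|$, we obtain on $\Omega$
\begin{equation}\label{compare}
 \log\|Y\|\le F+C\big(|\lambda|^{-2}+(1+t)\eta|\lambda|^{-1}\big),\qquad
 F\le\log\|Y\|+C(1+t).
\end{equation}

\medskip
\emph{Step 2. $F$ is bounded.} In this step the bounds depend on the solution.
If $\eta\ge R_1$, then $m_\pm=O(|\lambda|^{-1})$ on $[0,t]\times\R$. The second
equation in \eqref{lax} then gives
\[
 \partial_t\phi^-_1=(-2i\lambda^2+O(1))\phi^-_1,\qquad
 \partial_t\phi^+_2=(2i\lambda^2+O(1))\phi^+_2 .
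\]
Thus $Y$ is bounded for $\eta\ge R_1$, and so is $F$ by \eqref{compare}. For
$\eta\le R_1$ we use \eqref{crude}. Therefore
\[
 S:=\sup_{\eta\ge0}F<\infty ,
\]
and $Y$ is bounded on $\Omega$ by \eqref{compare}.

\medskip
\emph{Step 3. Comparison near the real axis.} Fix $\xi_0\in\R$ and let
$\rho=4R$. The function $\lambda\to\log\|\Phi(4\xi_0t,\lambda)\|$ is
subharmonic and vanishes on the real axis. By \eqref{crude} it is at most
$S+4t\rho^2$ in the upper half disc of radius $\rho$ centered at $\xi_0$. On
the vertical radius it coincides with $F$. The harmonic measure bound gives
\begin{equation}\label{strip}
 F(\lambda)\le\frac{\eta}{2R}\,(S+64R^2t),\qquad0\le\eta\le R .
\end{equation}
Every point of the closed upper half plane which is not interior to $\Omega$
has $\eta\le R$. At such points $F\le S/2+Ct$. In $\Omega$ we use
\eqref{compare} and the Phragm\'en--Lindel\"of principle for $\log\|Y\|$:
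\[
 F\le\sup_{\partial\Omega}\log\|Y\|+C(1+t)\le\sup_{\partial\Omega}F+C(1+t)
 \le\frac S2+C(1+t).
\]
Since $S$ is finite, we conclude that $S\les1+t$.

\medskip
\emph{Step 4. The bound for $q$.} On $\partial\Omega$ we have
$\eta\le R^3|\lambda|^{-2}$. Hence \eqref{compare} and \eqref{strip} give
\[
 \log\|Y\|\le C(1+t)|\lambda|^{-2}\qquad\text{on }\partial\Omega .
\]
The harmonic function $-\Im(\lambda+i)^{-1}=(\eta+1)|\lambda+i|^{-2}$ is at
least $\frac14|\lambda|^{-2}$ on $\Omega$. A second application of the
Phragm\'en--Lindel\"of principle yields
\begin{equation}\label{upper}
 \log\|Y(i\eta)\|\le\frac{C(1+t)}\eta,\qquad\eta\ge R .
\end{equation}

It remains to bound $\|Y\|$ from below. Let $s_1\ge s_2$ be the singular values
of $Y$. Let $\vartheta\in(0,\frac\pi2]$ be the angle between its columns
$Y_1,Y_2$, so that $|\langle Y_1,Y_2\rangle|=|Y_1||Y_2|\cos\vartheta$. Then
\[
 \frac{s_1}{s_2}+\frac{s_2}{s_1}
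 =\frac{|Y_1|^2+|Y_2|^2}{|Y_1||Y_2|\sin\vartheta}\ge\frac2{\sin\vartheta},
\]
and so $s_1/s_2\ge(1+\cos\vartheta)/\sin\vartheta$. Consequently
$\|Y\|^2\ge|\det Y|(1+\cos\vartheta)$.

The columns are parallel to $(1,m_-)^T$ and $(m_+,1)^T$, evaluated at $(t,0)$.
For $\lambda=i\eta$ with $\eta\to\infty$, the bound \eqref{masym} at time $t$
gives $\cos\vartheta=|q(t,0)|\eta^{-1}+o(\eta^{-1})$. In view of \eqref{det},
\[
 \liminf_{\eta\to\infty}\ \eta\log\|Y(i\eta)\|\ge\tfrac12|q(t,0)| .
\]
Together with \eqref{upper} this proves \eqref{foc}. \qed

\subsection{The defocusing case.}
Here $h$ is indefinite, but it is monotone in $x$. Indeed, \eqref{hid} gives
\begin{equation}\label{mono}
 \partial_xh=2\eta|\phi|^2,\qquad
 |(\partial_t-4\xi\partial_x)h|\le2\calA\,\partial_xh .
\end{equation}
Let $\lambda\in\Omega_k(R)$ and $h_\pm=\mp h(\phi^\pm)$. From the decay of
$\phi^\pm$ we obtain, at all times,
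\[
 h_+=2\eta\int_x^\infty|\phi^+|^2>0,\qquad h_-=2\eta\int_{-\infty}^x|\phi^-|^2>0 .
\]
Thus $m_\pm$ are holomorphic on $\Omega_k(R)$ and $|m_\pm|<1$ at all times.

\medskip
\emph{Step 1. The two ratios remain almost conjugate.} The Wronskian
$W=\phi_1^-\phi_2^+(1-m_+m_-)$ is a nonzero constant. We have the identity
\begin{equation}\label{dist}
 \frac{h_+h_-}{|W|^2}=\frac{(1-|m_+|^2)(1-|m_-|^2)}{|1-m_+m_-|^2}=1-\delta^2,
 \qquad\delta:=\frac{|m_+-\overline{m_-}|}{|1-m_+m_-|}.
\end{equation}
By \eqref{mono}, $h_\pm$ is nondecreasing in time along lines of velocity
$-4\xi\mp2\calA$. At time $0$ we have $|m_\pm|\le\frac12$, which gives
$|\partial_x\log h_\pm|\le4\eta$. Therefore
\[
 h_\pm(t,0)\ge h_\pm(0,4\xi t\pm2\calA t)\ge e^{-8\eta\calA t}h_\pm(0,4\xi t).
\]
By \eqref{dist} this implies
$\delta(t,0)^2\le16\eta\calA t+\delta(0,4\xi t)^2$. We estimate the last term by
\eqref{defect} and obtain
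\begin{equation}\label{almost}
 |m_+-\overline{m_-}|(t,0)\les(\eta\calA t)^{\frac12}+\frac\eta{|\lambda|^2}
 +\frac1{\eta|\lambda|^k},\qquad\lambda\in\Omega_k(R).
\end{equation}

\medskip
\emph{Step 2. The bound for $q$.} Let $L=R+(\calA t)^{1/k}$. Let $\Gamma$ be the
contour, oriented from left to right, given by
\[
 \eta=R\quad\text{for }|\xi|<L,\qquad
 \eta=RL^{-\frac k3}|\xi|^{-\frac{2k}3}\quad\text{for }|\xi|>L,
\]
and by two vertical segments at $\xi=\pm L$. The contour and the region above
it lie in $\Omega_k(R)$.

For large $|\lambda|$ this region also lies in $\Omega_k(R_1)$. There the error
in \eqref{masym} at time $t$ is $O(|\lambda|^{-2}+|\lambda|^{-k/3})$, with a
constant depending on the solution. This is $o(|\lambda|^{-1})$ because $k>3$.
We deform $\Gamma_r=\Gamma\cap\{|\lambda|\le r\}$ to a circular arc and find, at
the point $(t,0)$,
\[
 \lim_{r\to\infty}\int_{\Gamma_r}m_+\,d\lambda=-\frac\pi2q,\qquad
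 \lim_{r\to\infty}\int_{\Gamma_r}m_-\,d\lambda=\frac\pi2\bar q .
\]
We subtract the conjugate of the second identity from the first and use
$|m_\pm|<1$. This gives
\[
 \pi|q(t,0)|\le\int_\Gamma|m_+-\overline{m_-}|\,|d\xi|+2\int_\Gamma|d\eta| .
\]
The last integral is at most $2R$. The part $|\xi|\le L$ of the first one is at
most $4L$. For $|\xi|>L$ we use $\calA t\le L^k$ in \eqref{almost}, which bounds
the integrand by $C(L/|\xi|)^{k/3}+C\xi^{-2}$. Hence $|q(t,0)|\les L$.

The same estimate holds at every point of $[0,t]\times\R$, so
\[
 \calA\les1+(\calA t)^{\frac1k}.
\]
Since $\calA$ is finite, this implies \eqref{defoc}. \qed

\section{Colliding solitons}

In this section $\kappa=1$. The growth in Theorem \ref{sharp} comes from $N$
solitons which are well separated at time $0$ and meet at time $N$. It is known
that their amplitudes can add up at a collision, see for instance \cite{BT}.
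The point is to keep the initial data bounded uniformly in $N$.

\begin{prop}\label{solitons}
There are constants $D$ and $C_n$, $n\ge0$, such that for every integer $N\ge1$
there is a global regular solution $q^N$ with
\[
 |q^N(N,0)|\ge2N,\qquad
 |\partial_x^nq^N(0,x)|\le C_ne^{-\dist(x,[0,DN])}.
\]
\end{prop}

We use the classical description of multisolitons, see \cite{ZS}, \cite{FT}.
Let $\lambda_j=\xi_j+i\eta_j$, $1\le j\le N$, be distinct points of the upper
half plane, and set
\[
 b_j(\lambda)=\frac{\lambda-\lambda_j}{\lambda-\bar\lambda_j},\qquad
 b_E=\prod_{j\in E}b_j,\qquad b=\prod_{j=1}^Nb_j,\qquad
 \gamma_j=e^{-2i(\lambda_jx+2\lambda_j^2(t-N))}.
\]
For each $(t,x)$ there is a unique rational $2\times2$ matrix $\chi(\lambda)$,
with at most simple poles at the points $\bar\lambda_j$ and no other poles,
such that
\begin{equation}\label{chi}
 \chi(\infty)=I,\qquad\chi(\lambda)\chi(\bar\lambda)^*=I,\qquad\det\chi=b,\qquad
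 \chi(\lambda_j)\binom{\gamma_j}1=0 .
\end{equation}
The function $q=2i\lim_{\lambda\to\infty}\lambda\chi_{12}$ is a global regular
solution of \eqref{NLS}.

\begin{proof}[Proof of Proposition \ref{solitons}]
At $(t,x)=(N,0)$ all $\gamma_j$ equal $1$. There $\chi=I+(b-1)P$, where $P$ is
the orthogonal projection on $(1,1)^T$, and so $q(N,0)=2\sum_j\eta_j$.

\medskip
\emph{Step 1. Choice of the eigenvalues.} Let $\eta_j=1+\{j\sqrt2\}\in[1,2)$,
where $\{\cdot\}$ is the fractional part. Then $q(N,0)\ge2N$ and
\begin{equation}\label{sep}
 |\eta_i-\eta_j|\ge\frac1{4|i-j|},\qquad i\ne j .
\end{equation}
Whatever the real parts $\xi_j$ are, we have
\[
 0\le J_{ij}:=-\log|b_i(\lambda_j)|\le\log\frac4{|\eta_i-\eta_j|}.
\]
By \eqref{sep}, any $n+1$ consecutive terms of the sequence $(\eta_i)$ are
$\frac1{4n}$-separated. Hence
\begin{equation}\label{Jsum}
 \sum_{j<i\le j+n}J_{ij},\ \ \sum_{j-n\le i<j}J_{ij}\ \le\
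 \sum_{l=1}^n\log\frac{32n}l\le5n .
\end{equation}
Let $x_j=Dj$, where $D\ge10$ is a large absolute constant. We choose the
$\xi_j$ so that
\begin{equation}\label{fixed}
 2\eta_j(x_j-4N\xi_j)=\sum_{i<j}J_{ij}-\sum_{i>j}J_{ij},\qquad1\le j\le N .
\end{equation}
Solve the left-hand side for $\xi_j$ and regard the result as a function of
$(\xi_1,\dots,\xi_N)$. By \eqref{Jsum} this is a continuous map of $[-D,D]^N$
into itself. Brouwer's theorem provides a solution of \eqref{fixed}.

\medskip
\emph{Step 2. A linear system for $q(0,x)$.} We use the standard device of
moving poles between the columns, see for instance \cite{BJM}. From \eqref{chi}
we have $\chi_{22}=b\chi_{11}^\sharp$ and $\chi_{21}=-b\chi_{12}^\sharp$. The
last condition in \eqref{chi} therefore reads
\begin{equation}\label{res}
 \chi_{12}(\lambda_j)=-\gamma_j\chi_{11}(\lambda_j),\qquad
 \Res_{\bar\lambda_j}\chi_{11}=\bar\gamma_j\Res_{\bar\lambda_j}\chi_{12}.
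\end{equation}
For a subset $E$ of the indices let $f=\chi_{11}/b_E$ and
$g=\chi_{12}/b_{E^c}$. Define $\mu_j$ and $\epsilon_j$ by
\[
 \mu_j=\lambda_j,\quad
 \epsilon_j=-\frac{b_{E^c}(\lambda_j)}{\gamma_j\,b_E'(\lambda_j)}\quad(j\in E),
 \qquad
 \mu_j=\bar\lambda_j,\quad
 \bar\epsilon_j=\frac{\gamma_j\,b_E(\lambda_j)}{b_{E^c}'(\lambda_j)}\quad(j\notin E).
\]
The poles of $f$ are among the $\mu_j$, and those of $g$ are among the
$\bar\mu_j$. Computing the residues from \eqref{res} and $b_j^\sharp=1/b_j$, we
obtain
\[
 f(\lambda)=1+\sum_j\frac{\epsilon_j\,g(\mu_j)}{\lambda-\mu_j},\qquad
 g(\lambda)=-\sum_j\frac{\bar\epsilon_j\,f(\bar\mu_j)}{\lambda-\bar\mu_j}.
\]
Let $\beta_j$ be a square root of $\epsilon_j$, and set
$z_j=\bar\beta_jf(\bar\mu_j)$. With bars denoting entrywise conjugation, these
relations give
\begin{equation}\label{linsys}
 (I+\bar KK)z=\bar\beta,\qquad q=-2i\sum_j\bar\beta_jz_j,\qquad
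 K_{ij}=\frac{\beta_i\bar\beta_j}{\mu_i-\bar\mu_j}.
\end{equation}

\medskip
\emph{Step 3. Estimates at $t=0$.} Fix $x$ and take $E=\{j:x_j\le x\}$. We have
$|\gamma_j|=e^{2\eta_j(x-4N\xi_j)}$ and $|b_j'(\lambda_j)|=(2\eta_j)^{-1}$. Using
\eqref{fixed}, we find both for $j\in E$ and for $j\notin E$ that
\[
 \log|\epsilon_j|=\log(2\eta_j)-2\eta_j|x-x_j|+2\sum_{i\in E_j}J_{ij}.
\]
Here $E_j=\{i\in E:i>j\}$ if $j\in E$, and $E_j=\{i\notin E:i<j\}$ if
$j\notin E$. The set $E_j$ consists of at most $|x-x_j|/D$ consecutive indices
adjacent to $j$. By \eqref{Jsum} and $D\ge10$,
\[
 |\beta_j|^2=|\epsilon_j|\le4e^{-|x-x_j|}.
\]
By \eqref{sep} we also have $|\mu_i-\bar\mu_j|^{-1}\le1+4|i-j|$.

Let $x_{j_0}$ be a point closest to $x$ among the $x_j$. Then
$|K_{j_0j_0}|\le2$, and the moduli of all the other entries of $K$ add up to
$O(e^{-D/4})$. Thus $I+\bar KK$ differs by $O(e^{-D/4})$ from a diagonal matrix
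whose entries are at least $1$. For large $D$ it follows that
$\|(I+\bar KK)^{-1}\|\le2$.

Finally we differentiate \eqref{linsys} in $x$, keeping $E$ fixed. Each
$\beta_j$ is an exponential function of $x$ with rate at most $D+2$ in modulus.
All derivatives of $K$ are therefore bounded uniformly in $N$, and
\[
 |\partial_x^nq(0,x)|\les_n\sum_j|\beta_j|^2\les e^{-\dist(x,[0,DN])}. \qedhere
\]
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{MT}]
By the symmetry $q(t)\to\bar q(-t)$ we may restrict to positive times. Assume
first that $q_0\in C_b^\infty$. Theorem \ref{CT} gives a maximal regular
solution, and Theorem \ref{bound} shows that it is bounded on bounded subsets
of its lifespan. By part i) of Theorem \ref{CT} it is global.

Now let $q_0\in C_b^k$ with $k\ge4$. Its mollifications are bounded in $C^k_b$
by $\|q_0\|_{C^k_b}$ and converge to $q_0$ in $X^3$. By Theorem \ref{bound} and
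parts i), ii) of Theorem \ref{CT}, the corresponding solutions converge in
$C([0,T];X^3)\subset C([0,T];C^2_b)$ for every $T$. The limit is a solution and
satisfies \eqref{foc}, respectively \eqref{defoc}. Uniqueness is part iv) of
Theorem \ref{CT}.

Finally, suppose that a sequence of translates $q_0(\cdot+a_n)$ converges
uniformly. By \eqref{interp} it converges in $X^1$. By Lipschitz dependence,
$q(t,\cdot+a_n)$ then converges uniformly as well. The statement on almost
periodicity follows from Bochner's criterion and the corresponding criterion
for the inclusion of frequency modules, see \cite{Fi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
With $q^N$ from Proposition \ref{solitons}, we take
\[
 q_0(x)=\sum_{N\ge1}q^N(0,x-a_N).
\]
The intervals $a_N+[0,DN]$ are arranged from left to right with gaps of length
at least one. Then $q_0\in C_b^\infty$. There is a constant $M$, independent of
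the choice of the $a_N$, which bounds the $C^4_b$ norms of $q_0$ and of every
$q^N(0)$.

We claim that for each $N$ there is $L_N$ with the following property. If a
solution $p$ satisfies $\|p(0)\|_{C^4_b}\le M$ and $|p(0)-q^N(0)|\le1/L_N$ on
$[-L_N,L_N]$, then $|p(N,0)|\ge N$.

Otherwise there is a sequence of solutions $p_n$ with $|p_n(N,0)|<N$, whose data
are bounded in $C^4_b$ and converge to $q^N(0)$ locally uniformly. By
\eqref{foc} and Theorem \ref{CT} the sequence is bounded in
$L^\infty([0,N];C^2_b)$, and $\partial_tp_n$ is bounded by the equation. A
subsequence converges locally uniformly to a solution in
$L^\infty([0,N];W^{2,\infty})$ with datum $q^N(0)$. By uniqueness this solution
is $q^N$, which contradicts $|q^N(N,0)|\ge2N$.

We now take the gaps so large that, for each $N$, the terms of $q_0$ other than
the $N$-th add up to at most $1/L_N$ on $\{|x-a_N|\le L_N\}$. The claim, applied
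to $q(t,x+a_N)$, gives $|q(N,a_N)|\ge N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maps}]
Choose a Coulomb frame for $u_0$ and let $q_0=\frac12\psi_1$. By \eqref{return}
and induction on the order of the derivatives, $q_0\in C^\infty_b$. Theorem
\ref{MT} gives a global regular solution $q$, and Section \ref{CG} turns it into
a solution $u$ of \eqref{SM} with $|u_x|=2|q|$. The derivatives of $u$ are
bounded on bounded time intervals by \eqref{return}.

Any other solution in this class, with the same initial frame, produces a
regular solution of \eqref{NLS} with datum $q_0$. That solution is $q$, so the
two maps agree by uniqueness for \eqref{return}. The growth bound is
\eqref{foc}. It is attained by the map associated with the solution in Theorem
\ref{sharp}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{spaces}]
The norms $\|\cdot\|_{[N]}$ are translation invariant, so convolution with an
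$L^1$ function is bounded in each of them. We also have
$\|f\|_{[N]}\le\|f\|_{L^\infty}$ and
\begin{equation}\label{windows}
 \|f\|_{[N]}\le\max\big(1,(N'/N)^{\frac12}\big)\|f\|_{[N']}
\end{equation}
for dyadic $N,N'$.

i) The first embedding follows from
$\|P_Nf\|_{L^\infty}\les N^{-k}\|f\|_{W^{k,\infty}}$. The second follows from
Bernstein's inequality in the form
\[
 \|\partial_x^jP_Nf\|_{L^\infty}\les N^{j+\frac12}\sup_a\|P_Nf\|_{L^2(a,a+1)}
 \le N^{j+1}\|P_Nf\|_{[N]} .
\]

ii) Let $|t|\le1$. We have $e^{it\partial_x^2}P_Nf=k_{t,N}*P_Nf$, where
\[
 k_{t,N}(x)=\frac1{2\pi}\int e^{i(x\omega-t\omega^2)}\zeta(\omega/N)\,d\omega
\]
and $\zeta$ is a fixed smooth cutoff. If $|x|\ge CN$, then the derivative of
the phase is comparable to $x$ on the support of the integrand. Two
integrations by parts give $|k_{t,N}(x)|\les x^{-2}$ there.

Given an interval of length $N$, split $P_Nf$ into the part within distance
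$CN$ of the interval and the remainder. We estimate the first part by the $L^2$
boundedness of the multiplier, and the second by the kernel bound. This gives
\[
 \|e^{it\partial_x^2}P_Nf\|_{[N]}\les\|P_Nf\|_{[N]} .
\]
For fixed $N$ the map $t\to k_{t,N}$ is continuous in $L^1$, so strong
continuity follows by dominated convergence. The group property extends the
result to all $t$.

iii) Write $f_{<}=\sum_{N'<N/8}P_{N'}f$ and $f_{\ge}=f-f_{<}$, and similarly
for $g$. Then $P_N(fg)=P_N(f_{\ge}g+f_{<}g_{\ge})$. By \eqref{windows},
\[
 \|P_N(fg)\|_{[N]}\les\sum_{N'\ge N/8}\Big(\frac{N'}N\Big)^{\frac12}
 \big(\|P_{N'}f\|_{[N']}\|g\|_{L^\infty}+\|f\|_{L^\infty}\|P_{N'}g\|_{[N']}\big).
\]
We multiply by $N^s$ and sum over $N\le8N'$, using $s>\frac12$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BIKT} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, \emph{Equivariant
Schr\"odinger maps in two spatial dimensions}, Duke Math. J. 162 (2013),
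1967--2025.

\bibitem{BO} \'A. B\'enyi, K. Okoudjou, \emph{Local well-posedness of nonlinear
dispersive equations on modulation spaces}, Bull. Lond. Math. Soc. 41 (2009),
549--558.

\bibitem{BT} M. Bertola, A. Tovbis, \emph{Maximal amplitudes of finite-gap
solutions for the focusing nonlinear Schr\"odinger equation}, Comm. Math. Phys.
354 (2017), 525--547.

\bibitem{BJM} M. Borghese, R. Jenkins, K. McLaughlin, \emph{Long time
asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann.
Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 887--920.

\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for
certain lattice subsets and applications to nonlinear evolution equations. I},
Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{B00} J. Bourgain, \emph{Invariant measures for NLS in infinite
volume}, Comm. Math. Phys. 210 (2000), 605--620.

\bibitem{BE} A. Boutet de Monvel, I. Egorova, \emph{On solutions of nonlinear
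Schr\"odinger equations with Cantor-type spectrum}, J. Anal. Math. 72 (1997),
1--20.

\bibitem{CSU} N. Chang, J. Shatah, K. Uhlenbeck, \emph{Schr\"odinger maps},
Comm. Pure Appl. Math. 53 (2000), 590--602.

\bibitem{DSS1} B. Dodson, A. Soffer, T. Spencer, \emph{The nonlinear
Schr\"odinger equation on $\mathbb Z$ and $\R$ with bounded initial data:
examples and conjectures}, J. Stat. Phys. 180 (2020), 910--934.

\bibitem{DSS2} B. Dodson, A. Soffer, T. Spencer, \emph{Global well-posedness
for the cubic nonlinear Schr\"odinger equation with initial data lying in
$L^p$-based Sobolev spaces}, J. Math. Phys. 62 (2021).

\bibitem{FT} L. Faddeev, L. Takhtajan, \emph{Hamiltonian methods in the theory
of solitons}, Springer, 1987.

\bibitem{Fi} A. M. Fink, \emph{Almost periodic differential equations}, Lecture
Notes in Math. 377, Springer, 1974.

\bibitem{HKV} B. Harrop-Griffiths, R. Killip, M. Vi\c{s}an, \emph{Sharp
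well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12
(2024).

\bibitem{Ha} H. Hasimoto, \emph{A soliton on a vortex filament}, J. Fluid Mech.
51 (1972), 477--485.

\bibitem{Kl} F. Klaus, \emph{Wellposedness of NLS in modulation spaces}, J.
Fourier Anal. Appl. 29 (2023).

\bibitem{KK} F. Klaus, P. Kunstmann, \emph{Global wellposedness of NLS in
$H^1(\R)+H^s(\mathbb T)$}, J. Math. Anal. Appl. 514 (2022).

\bibitem{Ko} S. Kotani, \emph{Korteweg--de Vries flows with general initial
conditions}, Springer, 2023.

\bibitem{Oh1} T. Oh, \emph{On nonlinear Schr\"odinger equations with almost
periodic initial data}, SIAM J. Math. Anal. 47 (2015), 1253--1270.

\bibitem{Oh2} T. Oh, \emph{Global existence for the defocusing nonlinear
Schr\"odinger equations with limit periodic initial data}, Commun. Pure Appl.
Anal. 14 (2015), 1563--1580.

\bibitem{Ra} T. Ransford, \emph{Potential theory in the complex plane},
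Cambridge University Press, 1995.

\bibitem{Re} C. Remling, \emph{Generalized reflection coefficients}, Comm.
Math. Phys. 337 (2015), 1011--1026.

\bibitem{Ts} Y. Tsutsumi, \emph{$L^2$-solutions for nonlinear Schr\"odinger
equations and nonlinear groups}, Funkcial. Ekvac. 30 (1987), 115--125.

\bibitem{ZS} V. Zakharov, A. Shabat, \emph{Exact theory of two-dimensional
self-focusing and one-dimensional self-modulation of waves in nonlinear media},
Soviet Physics JETP 34 (1972), 62--69.

\bibitem{Zh} P. Zhidkov, \emph{Korteweg--de Vries and nonlinear Schr\"odinger
equations: qualitative theory}, Lecture Notes in Math. 1756, Springer, 2001.

\end{thebibliography}

\end{document}
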